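# Ballistic transport over exponentially long distances in weakly disordered Dirac and Weyl semimetals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that wave packets near the nodes of three-dimensional lattice Dirac and Weyl semimetals move ballistically at fixed weak disorder. For box disorder of width $W$ and a tuned mass, a packet of width $\xi$ contains a component of weight $Z(W)$ that follows a clean evolution with renormalized speed $v(W)$. This holds for times $t\ll \xi^2/[W^2\log(\xi/W)]$ and for widths up to $\exp(c_0/W^3)$, with rare regions included. We also obtain the leading loss of probability from the ballistic mode, which identifies this time window with the mean free time up to a logarithm. The proof uses a Poincaré inequality and concentration of measure in place of a diagrammatic expansion.

*Introduction.* Weak short-range disorder is perturbatively irrelevant at a three-dimensional Dirac or Weyl node [1]. Rare regions were nevertheless predicted to create states at the nodal energy [2]. This was disputed [3], and a recent instanton calculation supports a nonzero density of states [4]; see Ref. [5] for a review. Kobayashi, Wada, and Ohtsuki [6] proposed to characterize the disordered semimetal by its dynamics instead. In simulations with packets of width 10 and 40, they found a ballistic peak that slows down as the disorder grows. Simulations leave open how far this peak travels and how much probability it carries.

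Self-consistent Born and $T$-matrix calculations predict a renormalized cone with damping proportional to $E^2$ [7,8], but give no error bounds. Rigorous work on these semimetals treats a hierarchical model [9] and quasiperiodic potentials [10], and homogenization of random Dirac operators has been used to study effective gaps [11]. For random Schrödinger operators, the evolution is known to be nearly free up to times of about $W^{-2}$ [12], and results for longer times concern diffusion [13]. The closest dynamical theorems are for classical waves in random media [14]. They rely on ellipticity and on an exact zero mode, and a Dirac operator with a scalar potential has neither.

In this paper we prove ballistic transport for the two lattice models, the disorder distribution, and the initial states of Ref. [6]. To our knowledge it is the first such proof for a randomly disordered three-dimensional semimetal. It reaches distances exponentially large in $W^{-3}$, and it determines the weight, shape, speed, and initial decay of the ballistic mode. It requires $W$ below a constant that we do not evaluate, so it does not address the critical behavior also studied in Ref. [6].

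*Dirac model.* Both models are defined on $\mathbb Z^3$ and have the form
$$H=H_0+m\beta+V(\mathbf r),\tag{1}$$
where the $V(\mathbf r)$ are independent and uniform in $[-W/2,W/2]$. For the Dirac semimetal (DSM),
$$H_0(k)=2\sum_{\mu}\alpha_\mu\sin k_\mu+\Big(1-\sum_\mu\cos k_\mu\Big)\beta,\tag{2}$$
with $\mu=x,y,z$ and anticommuting $4\times4$ Dirac matrices. In the notation of Ref. [6], $u=2$, $m_2=1$, and $m_0=-2+m$. There are $N=3$ nodes, at $(\pi,0,0)$ and its permutations.

*Weyl model.* For the Weyl semimetal (WSM), $\beta=\sigma_x$, $m_0=-1+m$, and
$$H_0(k)=2\sigma_y\sin k_y+2\sigma_z\sin k_z+\Big(2-\sum_\mu\cos k_\mu\Big)\sigma_x.\tag{3}$$
There are $N=2$ nodes, at $(\pm\pi/2,0,0)$.

We write $k=K+q$, with $K$ the nearest node. In both models $H_0(k)^2=d(k)^2$ is a scalar, with $d(k)$ comparable to $|q|$, and
$$H_0(K+q)=\sum_\mu v^0_\mu q_\mu\Gamma_\mu+O(q^2).\tag{4}$$
Here $\Gamma_\mu=\pm\alpha_\mu$ and $v^0=(2,2,2)$ for the DSM, while $\Gamma_\mu=\pm\sigma_\mu$ and $v^0=(1,2,2)$ for the WSM.

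*Wave packets and main result.* Let $\mathbb E$ be the disorder average and $\int_k=\int d^3k/(2\pi)^3$. We use $|X|$ for the Euclidean norm of a spinor or matrix, and $\|X\|^2=\mathbb E|X|^2$. For a function $X$ of the potential, $X[\mathbf r]$ is its value on the shifted potential $V(\mathbf r+\cdot)$. The letter $C$ denotes constants that depend only on the model.

Fix a node $K$. We shall construct numbers $Z,v_\mu$ and a random matrix $\Phi$ with $\mathbb E\Phi=1$ and $\mathbb E\Phi^\dagger\Phi=1/Z$. They define a dressing map and a clean Hamiltonian,
$$(J\psi)(\mathbf r)=\sqrt Z\,\Phi[\mathbf r]\psi(\mathbf r),\qquad h(q)=ZH_0(K+q)+\sum_\mu(v_\mu-Zv^0_\mu)q_\mu\Gamma_\mu.\tag{5}$$
Thus $h(q)=\sum_\mu v_\mu q_\mu\Gamma_\mu+O(q^2)$. Errors are measured by
$$\delta(\epsilon,t)=W\sqrt{\epsilon+\epsilon^2|t|}+W^2\epsilon^2\ell\,|t|,\qquad \ell=\log\frac1{W\epsilon}.\tag{6}$$

The initial state of Ref. [6], in the limit of infinite cross section, is
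$$\psi(\mathbf r,0)=f(x)e^{iK\cdot\mathbf r}\phi,\qquad f(x)=\Big(\frac{2}{\pi\xi^2}\Big)^{1/4}e^{-x^2/\xi^2},\tag{7}$$
where $\Gamma_x\phi=\phi$ and $|\phi|=1$. Its density profile is $F(x,t)=\mathbb E|\psi(\mathbf r,t)|^2$. By the ergodic theorem, $F$ is also the cross-section average in almost every sample.

**Theorem 1.** There are $W_0,c_0,\epsilon_0>0$ such that, for each $0<W\le W_0$, one can choose $m=O(W^2)$ and $Z,v_\mu,\Phi$ with the following properties.

(a) With $I=\int_k d(k)^{-2}$,
$$Z=1-\frac{IW^2}{12}+O(W^3),\qquad \frac{v_\mu}{v_\mu^0}=1-\frac{IW^2}{12}+O(W^3).\tag{8}$$

(b) Let $e^{-c_0/W^3}\le\epsilon\le\epsilon_0$, and let $\psi_0$ be a nonrandom normalized state whose momenta lie within $\epsilon$ of $K$. For all $t$,
$$\mathbb E\sum_{\mathbf r}\big|(e^{-iHt}J\psi_0-Je^{-iht}\psi_0)(\mathbf r)\big|^2\le C\delta(\epsilon,t)^2.\tag{9}$$

(c) For the undressed packet (7) with $1\le\xi\le e^{c_0/W^3}$, the density is a sum $F=F_{\rm b}+F_{\rm r}$ of nonnegative parts, and
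$$\sum_x\big|F_{\rm b}(x,t)-Zf(x-v_xt)^2\big|\le C\Big[\delta(1/\xi,t)+\frac1\xi+\frac{|t|}{\xi^3}\Big].\tag{10}$$

The last two terms in Eq. (10) are lattice effects, present also at $W=0$. As an example, take $\xi=e^{c_0/W^3}$ and $t=\xi^{3/2}$. The peak then travels about $\xi^{1/2}$ times its own width, and the error is $O(\xi^{-1/4})$.

*Dressed plane waves.* We use the stationary Floquet–Bloch decomposition [14,15]. Write $H_0(k)=\sum_{\mathbf r}T_{\mathbf r}e^{ik\cdot\mathbf r}$. On waves $e^{ik\cdot\mathbf r}\varphi[\mathbf r]$, the Hamiltonian acts through
$$H_k\varphi=\sum_{\mathbf r}T_{\mathbf r}e^{ik\cdot\mathbf r}\varphi[\mathbf r]+(m\beta+V(0))\varphi.\tag{11}$$
This is a bounded self-adjoint operator on square-integrable random spinors. It acts on matrices column by column.

Let $\omega=E+i\eta$ with $\eta>0$, let $Q=1-\mathbb E$, and let $R=(QH_kQ-\omega)^{-1}$ on the range of $Q$. Define
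$$\chi=-RV(0),\quad \Psi=1+\chi,\quad \Sigma=\mathbb E[V(0)\chi],\quad D=H_0(k)+m\beta+\Sigma-\omega.\tag{12}$$
Projecting with $Q$ and $\mathbb E$, and using $\operatorname{Im}R=\eta R^\dagger R$, gives
$$(H_k-\omega)\Psi=D,\qquad \operatorname{Im}D=-\eta\,\mathbb E\Psi^\dagger\Psi,\tag{13}$$
where Re and Im are taken in the matrix sense. Put $g=D^{-1}$, $G=(H-\omega)^{-1}$, and $G_{\mathbf r}=G(0,\mathbf r)e^{ik\cdot\mathbf r}$. Then
$$\sum_{\mathbf r}G_{\mathbf r}=\Psi g.\tag{14}$$
So $g$ is the Fourier transform of $\bar G=\mathbb EG$, and $\Sigma$ is the exact self-energy.

Let $\partial$ be a derivative in $k_\mu$ or $\omega$, and let $\tilde\chi=\chi(k,\bar\omega)$. Differentiating $R$ gives
$$\partial\chi=-R\,\partial(H_k-\omega)\,\chi,\qquad \partial\Sigma=\mathbb E\big[\tilde\chi^\dagger\,\partial(H_k-\omega)\,\chi\big].\tag{15}$$
Since $R$ is normal, $\|\tilde\chi\|=\|\chi\|$, and hence $|\partial\Sigma|\le C\|\chi\|^2$. The same holds for derivatives in $m$.

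The symmetries of the ensemble imply
$$\Sigma(K,i\eta)=b\beta-i\eta a,\qquad \operatorname{Re}\partial_{k_\mu}\Sigma(K,i\eta)=b_\mu\Gamma_\mu,\tag{16}$$
with real scalars $a,b,b_\mu$. To check this, note first that $\Sigma(k,\bar\omega)=\Sigma(k,\omega)^\dagger$.

For the DSM, let $\gamma=\alpha_x\alpha_y\alpha_z\beta$. Conjugation by $\gamma\alpha_\mu$ reverses only $\alpha_\mu$, and is equivalent to $k_\mu\to-k_\mu$. Hence $\Sigma(K)$ is a combination of $1$ and $\beta$, and $\partial_{k_\mu}\Sigma(K)$ is a combination of $\alpha_\mu$ and $\alpha_\mu\beta$. The symmetry $V\to-V$ gives $\gamma\Sigma\gamma=-\Sigma^\dagger$ at $\omega=i\eta$, and Eq. (16) follows.

For the WSM, rotation about the $x$ axis gives $\sigma_x\Sigma(k)\sigma_x=\Sigma(k_x,-k_y,-k_z)$. Transposition combined with inversion gives $\Sigma(k)^T=\Sigma(k_x,-k_y,k_z)$. Together with $V\to-V$, it also gives $\sigma_y\Sigma^T\sigma_y=-\Sigma^\dagger$ at $\omega=i\eta$. The scalar part of $\Sigma$ is therefore imaginary and its Pauli components are real. The $\sigma_y$ component is odd in $k_y$, the $\sigma_z$ component is odd in $k_z$, and all other parities in $k_y,k_z$ are even. This gives Eq. (16).

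In both models the nodes are related by lattice symmetries, so they share the same $a$ and $b$.

*Fluctuations of the dressing.* We use three standard facts. The first is the Poincaré inequality for a product of intervals [16],
$$\|X-\mathbb EX\|^2\le\frac{W^2}{\pi^2}\sum_{\mathbf r}\Big\|\frac{\partial X}{\partial V(\mathbf r)}\Big\|^2.\tag{17}$$
The second is concentration on the cube, a consequence of Gaussian isoperimetry [16]. If $\mathbb P(\mathcal S)\ge1/2$, then
$$\mathbb P\big(\operatorname{dist}_{\ell^2}(V,\mathcal S)\ge W\sqrt s\big)\le e^{-\pi s}.\tag{18}$$
The third is the Combes–Thomas bound [17], valid for every $V$ when $\eta\le1$:
$$|G(\mathbf r,\mathbf r')|\le C\eta^{-1}e^{-\eta|\mathbf r-\mathbf r'|/C}.\tag{19}$$
The use of variance inequalities to bound such dressings comes from stochastic homogenization [18]. Concentration of resolvent entries is used for the Anderson model in Ref. [13].

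Let $\eta_*=e^{-c/W^3}$. We call $\omega$ *admissible* if
$$|E|\le E_0,\qquad \eta_*\le\eta\le1,\qquad W^2E^2\log\frac1{W\eta}\le c\eta.\tag{20}$$
Admissibility is preserved when $\eta$ increases up to 1 or $|E|$ decreases. Put
$$U=\sup_k\|\chi\|^2,\quad U'=\sup_{k,\partial}\|\partial\chi\|^2,\quad \kappa=1+\frac{E^2}{\eta},\quad \kappa'=\frac1\eta+\frac{E^2}{\eta^3}.\tag{21}$$

In Lemmas 1–3 we assume that $\omega$ is admissible, that $|m|\le1$, and that
$$U\le2BW^2\kappa,\qquad |D(K,\omega)+\omega|\le c_1|\omega|\ \text{ at each node}.\tag{22}$$
We remove assumption (22) afterwards. The constants are chosen in the following order: $c_1,E_0$ small, $B\ge1$ large, $c$ small, and $W_0$ small. Since $W^2\kappa\le W^2+c$, we may assume $U\le c_1$. Until $B$ is fixed in Lemma 3, $C$ is independent of $B$. The three lemmas also hold at $\bar\omega$, with the same proofs.

**Lemma 1.** There is a constant $C_0$ such that $|g|\le C/(|q|+\eta)$ for $|q|\ge C_0|E|$, and
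$$\int_{|q|\le C_0|E|}|g|^n\le CE^2\eta^{1-n}\qquad(n=2,4).\tag{23}$$
In particular, $\int_k|g|^2\le C\kappa$ and $\int_k|\partial g|^2\le C\int_k|g|^4\le C\kappa'$.

*Proof.* Equations (15) and (22) give
$$|D-H_0(k)+\omega|\le Cc_1(|q|+|\omega|).\tag{24}$$
Choose $C_0$ so that $d(k)\ge2|E|$ whenever $|q|\ge C_0|E|$. A Neumann series then gives the first bound. If $|E|\le\eta$, Eq. (23) follows from $|g|\le C/\eta$.

Suppose now that $|E|>\eta$. By Eq. (13), $\eta\le-\operatorname{Im}D\le2\eta$. Thus $|g|\le C/(\eta+\min_j|\nu_j|)$, where the $\nu_j$ are the eigenvalues of $\operatorname{Re}D$. Along a ray from a node, with $p=|q|\le C_0|E|$, Eqs. (4), (15), and (24) give
$$p\,\partial_p\operatorname{Re}D=\operatorname{Re}D+E+O\big((c_1+E_0)|E|\big).$$
By the Hellmann–Feynman formula, $\operatorname{sgn}(E)\,\partial_p\nu_j\ge1/(2C_0)$ whenever $|\nu_j|\le|E|/4$. Each eigenvalue therefore crosses this window at most once, with slope bounded below. It follows that $\int dp\,(\eta+|\nu_j|)^{-n}\le C\eta^{1-n}$, which proves Eq. (23). Finally, $\partial g=-g(\partial D)g$ and $|\partial D|\le C$. ∎

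The next lemma controls rare regions.

**Lemma 2.** Let $L=(W\eta)^{-2}$. For each $k$, outside an event of probability at most $C(W\eta)^{50}$,
$$\max_{|\mathbf r|\le L}|\Psi[\mathbf r]|\le C,\qquad \sum_{\mathbf r}|G(0,\mathbf r)|^2\le C\kappa.\tag{25}$$

*Proof.* Consider the three variables
$$|\Psi|^2,\qquad \sum_{\mathbf r}|G_{\mathbf r}|^2,\qquad \sum_{\mathbf r}|G_{\mathbf r}-\bar G_{\mathbf r}|^2.$$
By Eq. (14), Parseval's identity, and Lemma 1, their means are at most $C$, $C\kappa$, and $C\kappa U$. Let $\mathcal S$ be the event that none exceeds six times its mean. Then $\mathbb P(\mathcal S)\ge1/2$.

Take $s=20\log(1/W\eta)$. By Eq. (18) and a union bound, the following holds outside an event of probability $CL^6e^{-\pi s}\le C(W\eta)^{50}$. For every $|\mathbf r|\le L^2$ there is a potential $V'$, depending on $\mathbf r$, such that $V'(\mathbf r+\cdot)\in\mathcal S$ and $w=V-V'$ satisfies
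$$\sum w^2\le W^2s,\qquad |w|\le W.$$
We claim that the resolvent $G'$ for $V'$ obeys
$$\sum_{\mathbf r'}|G'(\mathbf r,\mathbf r')|\,|w(\mathbf r')|\le\tfrac14.\tag{26}$$

Translate so that $\mathbf r=0$. Let $\rho=s^{-1/3}+C_0|E|$, and let $\zeta(k)$ decrease linearly in $|q|$ from 1 for $|q|\le\rho$ to 0 for $|q|\ge2\rho$. Split $\bar G=\bar G_<+\bar G_>$ according to $g=\zeta g+(1-\zeta)g$. The definition of $\mathcal S$, Lemma 1, and Parseval's identity give
$$\sum|G'-\bar G|^2\le CBW^2\kappa^2,\qquad \sum|\bar G_<|^2\le C\Big(\rho+\frac{E^2}\eta\Big),\qquad \sum(1+|\mathbf r'|^2)|\bar G_>|^2\le\frac C\rho.$$
Splitting the next sum at $|\mathbf r'|=s^{1/3}$ and using both bounds on $w$, we find
$$\sum_{\mathbf r'}\frac{w(\mathbf r')^2}{1+|\mathbf r'|^2}\le CW^2s^{1/3}.$$
By the Cauchy–Schwarz inequality, the left side of Eq. (26) is at most
$$C\Big[\sqrt{Bs}\,W^2\kappa+W\sqrt{s(|E|+E^2/\eta)}+Ws^{1/3}\Big].$$
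Admissibility gives $W^3s\le40c$ and $W^2sE^2/\eta\le20c$. Also $|E|\le\eta+E^2/\eta$ and $W^2s\eta\le20W$. So Eq. (26) holds for small $c$ and $W_0$.

Now let $\psi=Gj$, where either $j(\mathbf r')=e^{ik\cdot\mathbf r'}D$ or $j$ is any unit vector in $\ell^2$. Since $|D|\le C$, Eq. (19) gives $\sup|\psi|\le C\eta^{-4}$. The definition of $\mathcal S$ gives $|(G'j)(\mathbf r)|\le M$, with $M=C$ in the first case and $M=C\sqrt\kappa$ in the second. Insert Eq. (26) into $\psi=G'j-G'w\psi$, and use Eq. (19) for distances above $L$. This yields
$$|\psi(\mathbf r)|\le M+1+\tfrac14\max_{|\mathbf r'-\mathbf r|\le L}|\psi(\mathbf r')|\qquad(|\mathbf r|\le L^2).$$
After $\lfloor L\rfloor$ iterations we obtain $|\psi(\mathbf r)|\le C(M+1)$ for $|\mathbf r|\le L$. The two choices of $j$ give the two bounds in Eq. (25). ∎

**Lemma 3.** Let $\chi^0=-\sum_{\mathbf r}\bar G_{\mathbf r}V(\mathbf r)$. For a suitable $B$,
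$$U\le BW^2\kappa,\qquad U'\le CW^2\kappa',\tag{27}$$
$$\|\chi-\chi^0\|^2\le CW^4\kappa^2,\qquad \|\partial(\chi-\chi^0)\|^2\le CW^4\kappa\kappa'.\tag{28}$$

*Proof.* The matrix $D$ is nonrandom, so Eq. (14) gives $\partial\Psi/\partial V(\mathbf r)=-G_{\mathbf r}\Psi[\mathbf r]$. Hence
$$-\frac{\partial(\chi-\chi^0)}{\partial V(\mathbf r)}=(G_{\mathbf r}-\bar G_{\mathbf r})\Psi[\mathbf r]+\bar G_{\mathbf r}\chi[\mathbf r].\tag{29}$$
By Eq. (19), $\sum|G_{\mathbf r}|$ and $|\Psi|$ are always at most $C\eta^{-4}$, while $\sum|\partial G_{\mathbf r}|$ and $|\partial\chi|$ are at most $C\eta^{-8}$. The exceptional event of Lemma 2 and the sites $|\mathbf r|>L$ therefore contribute at most $CW^2$ to each sum below.

Apply Eq. (17) to $\chi-\chi^0$, which has mean zero. Equations (25) and (29) give
$$\|\chi-\chi^0\|^2\le CW^2(\kappa U+W^2).$$
Also $\|\chi^0\|^2=(W^2/12)\int_k|g|^2\le CW^2\kappa$. Since $U\le1$, we get $U\le CW^2\kappa$ with $C$ independent of $B$. We take $B$ to be at least this constant. This proves the first bounds in Eqs. (27) and (28).

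The $\partial$ derivative of the right side of Eq. (29) is
$$\partial(G_{\mathbf r}-\bar G_{\mathbf r})\,\Psi[\mathbf r]+(\partial\bar G_{\mathbf r})\chi[\mathbf r]+G_{\mathbf r}\,\partial\chi[\mathbf r].$$
We sum the mean squares of these terms over $\mathbf r$. By Eq. (25) and Parseval's identity, the first gives at most $C\int_k\|\partial(\chi g)\|^2\le C(\kappa U'+\kappa'U)$. The second gives at most $C\kappa'U$. For the third, translation invariance and $G^\dagger G=GG^\dagger$ give
$$\mathbb E\sum_{\mathbf r}|G_{\mathbf r}|^2|\partial\chi[\mathbf r]|^2=\mathbb E\Big[|\partial\chi|^2\sum_{\mathbf r}|G_{\mathbf r}|^2\Big]\le C\kappa U'+CW^2.$$
Thus $\|\partial(\chi-\chi^0)\|^2\le CW^2(\kappa U'+\kappa'U+W^2)$. Moreover $\|\partial\chi^0\|^2\le CW^2\kappa'$. Since $U'$ is finite and $W^2\kappa$ is small, the term containing $U'$ can be absorbed. The remaining bounds follow. ∎

*Stability of the cones.* Lemma 3 improves the first inequality in Eq. (22) by a factor of two. This lets us remove that assumption by continuity, while tuning the mass so that the node stays at $K$.

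On the imaginary axis, consider the equation $m+b(\eta,m)=0$. At $\eta=1$ the operator norm of $R$ is at most 1, so $U\le W^2$, and there is a solution $m(1)=O(W^2)$. At any solution, $|D(K,i\eta)+i\eta|\le\eta U$. Hence $U\le2BW^2$ implies Eq. (22), and then $U\le BW^2$. By continuity and the implicit function theorem, the solution extends down to $\eta_*$, with
$$\frac{dm}{d\eta}=-\frac{\partial_\eta b}{1+\partial_mb}=O(W^2).$$

From now on we fix $m=m(\eta_*)$. It differs from $m(\eta)$ by at most $CW^2\eta$. By the resolvent identity, this change multiplies $U(i\eta)$ by at most $1+CW^2$, and it leaves $|D(K,i\eta)+i\eta|\le CW^2\eta$. So Eq. (22) holds at $i\eta$ for all $\eta_*\le\eta\le1$.

Next move horizontally from $i\eta$ to an admissible $\omega$. As long as Eq. (22) holds, Eqs. (15) and (27) give $U\le BW^2\kappa$ and
$$|D(K,\omega)+\omega|\le CW^2\kappa|\omega|\le c_1|\omega|/2.$$
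Neither inequality in Eq. (22) can therefore become an equality. Lemmas 1–3 thus hold for every admissible $\omega$.

We now define, with $a$ and $b_\mu$ evaluated at $\eta_*$,
$$\Phi=\Psi(K,i\eta_*),\qquad Z=\frac1{1+a},\qquad v_\mu=Z(v_\mu^0+b_\mu).\tag{30}$$
Equations (13) and (16) give $\mathbb E\Phi^\dagger\Phi=1/Z$ and $D(K,i\eta_*)=-i\eta_*/Z$.

**Lemma 4.** If $\omega$ is admissible and $\max(|q|,|\omega|,\eta_*^{1/2})\le\epsilon\le E_0$, then
$$\Big|D(K+q,\omega)-\frac{h(q)-\omega}Z\Big|\le CW^2\epsilon^2\log\frac1\eta,\qquad \|\Psi(K+q,\omega)-\Phi\|\le\frac{CW\epsilon}{\sqrt\eta}.\tag{31}$$

*Proof.* Differentiate the formula for $\partial\Sigma$ in Eq. (15) twice more. Each resulting term contains at most two factors $R$ between $\tilde\chi^\dagger$ and $\chi$. By the first formula in Eq. (15), it is a matrix element of a bounded operator between $\tilde\chi$ or $\partial\tilde\chi$ and $\chi$ or $\partial\chi$. Hence $|\partial^3\Sigma|\le CW^2\kappa'$. At $\eta=1$ we have $|\partial^2\Sigma|\le CW^2$, and integrating downward gives
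$$|\partial^2\Sigma|\le CW^2\Big(1+\log\frac1\eta+\frac{E^2}{\eta^2}\Big).\tag{32}$$

At $(K,i\eta_*)$, normality of $R$ gives $\|\tilde\chi-\chi\|=2\eta_*\|\partial_\omega\chi\|\le CW\eta_*^{1/2}$. Replacing $\tilde\chi$ by $\chi$ in Eq. (15) then shows that $\partial_\omega D=-1/Z$ and $\partial_{k_\mu}\Sigma=b_\mu\Gamma_\mu$ at this point, up to $O(W^2\epsilon)$.

Follow the path
$$(K,i\eta_*)\to(K,i\epsilon)\to(K+q,E+i\epsilon)\to(K+q,\omega).$$
By Eq. (32), $\partial\Sigma$ changes by at most $CW^2\epsilon\log(1/\epsilon)$ along the first two segments. At height $\eta'$ on the third segment, the additional change is at most $CW^2[\epsilon\log(1/\epsilon)+\epsilon^2/\eta']$. One more integration gives the first bound. Integrating $\|\partial\chi\|\le CW\sqrt{\kappa'}$ along the same path gives the second. ∎

Equation (31) shows that $g\simeq Z(h-\omega)^{-1}$ whenever $\eta\gg W^2\epsilon^2\log(1/\eta)$. The broadened spectral function therefore has a cone whose slope is the packet speed of Theorem 1. The agreement of these two speeds was observed numerically in Ref. [6].

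*Renormalized speed.* We prove Theorem 1(a). At $\omega=i\eta_*$, Eq. (24) holds with $c_1$ replaced by $CW^2$. So $g$ equals $g_0=(H_0-i\eta_*)^{-1}$ up to a relative error $O(W^2)$. By Eq. (28), we may replace $\chi$ by $\chi^0$ in quadratic expressions, with error $O(W^3)$. This gives
$$a=\frac{W^2}{12}\int_kg_0^\dagger g_0+O(W^3),\qquad \partial_{k_\mu}\Sigma=\frac{W^2}{12}\int_kg_0(\partial_{k_\mu}H_0)g_0+O(W^3).$$
The first integral is $I+O(\eta_*)$. The second vanishes, because its integrand is $-\partial_{k_\mu}g_0$. Equation (8) now follows from Eq. (30).

*Ballistic motion.* Take $c_0=c/3$ and $\epsilon_0$ small. For a constant spinor $\phi$ we write $J\phi=\sqrt Z\,\Phi\phi$, which defines an isometry. We first show that, for $|q|\le\epsilon$, $k=K+q$, and $|\phi|=1$,
$$\|(e^{-iH_kt}J-Je^{-ih(q)t})\phi\|\le C\delta(\epsilon,t).\tag{33}$$
It suffices to treat an eigenvector, $h(q)\phi=E\phi$, where $|E|\le C\epsilon$.

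Put $\mathcal E=W^2\epsilon^2\ell$. The left side of Eq. (33) is at most 2, so we may assume that $\mathcal E|t|$ is below a small constant. Let $\eta=\min(\epsilon,1/|t|)$. Then $\mathcal E/\eta$ is small, $\eta\ge W^2\epsilon^2\ge\eta_*$, and $\log(1/W\eta)\le3\ell$. Hence $E+i\eta$ and $E+2i\eta$ are admissible.

Label quantities at these two energies by 1 and 2, and set $\Psi^\sharp=2\Psi_1-\Psi_2$. Equation (13) gives
$$(H_k-E)\Psi^\sharp=2D_1-D_2+2i\eta(\Psi_1-\Psi_2).$$
By Lemma 4, applied with $C\epsilon$ in place of $\epsilon$, we have $2D_1-D_2=(h-E)/Z+O(\mathcal E)$. The same lemma then gives
$$\|(H_k-E)\Psi^\sharp\phi\|\le C(\mathcal E+W\epsilon\sqrt\eta),\qquad \|\Psi^\sharp-\Phi\|\le CW\epsilon/\sqrt\eta.$$
Duhamel's formula bounds the left side of Eq. (33) by
$$C\big[W\epsilon/\sqrt\eta+|t|(\mathcal E+W\epsilon\sqrt\eta)\big]\le C\delta(\epsilon,t).$$

A superposition $\psi(\mathbf r)=\int_ke^{ik\cdot\mathbf r}\varphi_k[\mathbf r]$ satisfies $\mathbb E\sum_{\mathbf r}|\psi|^2=\int_k\|\varphi_k\|^2$. Thus Eq. (33) proves Theorem 1(b).

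For part (c), define $\psi_{\rm b}(\mathbf r,t)=\sqrt Z\,\mathbb E\big[\Phi[\mathbf r]^\dagger\psi(\mathbf r,t)\big]$. Since $J$ is an isometry at each site,
$$F=|\psi_{\rm b}|^2+\mathbb E|\psi-J\psi_{\rm b}|^2\equiv F_{\rm b}+F_{\rm r}.\tag{34}$$
The packet (7) is a superposition of momenta $k=K+p\,\mathbf e_x$. For each of them, the adjoint of Eq. (33) at time $-t$ gives the amplitude of $\psi_{\rm b}$:
$$J^\dagger e^{-iH_kt}\phi=\sqrt Z\,e^{-iht}\phi+O(\delta(\epsilon,t)),\qquad \epsilon=\max(|p|,1/\xi).$$
On this line $h=[v_xp+O(p^3)]\Gamma_x$, apart from a term $O(p^2)\beta$ in the DSM that anticommutes with $\Gamma_x$. Therefore
$$e^{-iht}\phi=e^{-iv_xpt}\phi+O(|p|+|t||p|^3).$$
We integrate the squared error against the Gaussian momentum distribution, using $\delta(\epsilon,t)\le(\epsilon\xi)^2\delta(1/\xi,t)$. The range $\epsilon>\epsilon_0$ contributes $O(1/\xi)$ in norm. So the $\ell^2$ distance in $x$ between $\psi_{\rm b}$ and $\sqrt Zf(x-v_xt)e^{iK\cdot\mathbf r}\phi$ is bounded by the right side of Eq. (10). Both functions have bounded norm, and the Cauchy–Schwarz inequality gives Eq. (10). This completes the proof of Theorem 1. ∎

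*Decay of the ballistic mode.* The term $W\epsilon\sqrt{|t|}$ in Eq. (6) describes real scattering and cannot be improved. To see this, let $h(q)\phi=E\phi$ with $|\phi|=1$. The survival amplitude of the corresponding dressed plane wave is
$$\mathcal A(t)=\mathbb E\big[(J\phi)^\dagger e^{-i(H_k-E)t}J\phi\big].$$

**Theorem 2.** Let $\epsilon=|q|\ge e^{-c_0/W^3}$. In any limit with $W\to0$, $\epsilon\to0$, $\epsilon t\to\infty$, and $W^2\epsilon^2\ell^2t\to0$,
$$|\mathcal A(t)|^2=1-[1+o(1)]\frac t\tau,\qquad \frac1\tau=\frac{NW^2E^2}{24\pi v_x^0v_y^0v_z^0}.\tag{35}$$

The rate is $W^2E^2/64\pi$ for the DSM and $W^2E^2/48\pi$ for the WSM. It has the familiar golden-rule form [7,8]. The theorem shows that it remains correct down to exponentially small energies.

*Proof.* Put $\vartheta=W\epsilon\sqrt t$, which is comparable to $\sqrt{t/\tau}$. The assumptions give $\vartheta\to0$, $\mathcal Et=o(\vartheta)$, and $W\sqrt\epsilon=o(\vartheta)$. Fix $\lambda>0$ and let
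$$\eta=\lambda/t,\quad \omega=E+i\eta,\quad \omega'=E+i\epsilon,\quad Y=[\Psi(\omega')-\Psi(\omega)]\phi.$$

We first compute $\|Y\|$. Integrating the second bound in Eq. (28) from $\omega$ to $\omega'$ shows that replacing $\chi$ by $\chi^0$ changes $Y$ by $O(W\sqrt\kappa\,\vartheta)=o(\vartheta)$. Hence
$$\|Y\|^2=\frac{W^2}{12}\int_{k'}\big|[g(k',\omega')-g(k',\omega)]\phi\big|^2+o(\vartheta^2).$$
By Lemma 1, the region $|q'|\ge C\epsilon$ contributes $O(\epsilon)$ to the integral. In the remaining region, the integral of $|g(k',\omega')|^2$ is also $O(\epsilon)$. Both are small compared with $\epsilon^2t$.

In that region, Lemma 4 gives $g(k',\omega)=Z(h-\omega)^{-1}[1+o(1)]$ near each node. The eigenvalues of $h(q')$ are $\pm\varepsilon(q')$, where $\varepsilon^2=\sum_\mu v_\mu^2q_\mu'^2+O(|q'|^3)$ is smooth. The projectors are $(1\pm h/\varepsilon)/2$, and $h/\varepsilon$ is odd in $q'$ to leading order. Each node therefore contributes $[1+o(1)]E^2/(4\pi v_x^0v_y^0v_z^0\eta)$, so that
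$$\|Y\|^2=[1+o(1)]\frac{t}{2\lambda\tau}.\tag{36}$$

Next, Eqs. (13) and (31) give
$$(H_k-E)\Psi(\omega')\phi=i\epsilon\,[\Psi(\omega')-1/Z]\phi+O(\mathcal E),$$
$$(H_k-\omega)Y=i(\epsilon-\eta)[\Psi(\omega')-1/Z]\phi+O(\mathcal E).$$
Compare these equations and apply $(H_k-\omega)^{-1}$. The operator $(H_k-E)/(H_k-\omega)$ has norm at most 1, and $\|\Psi(\omega')-\Phi\|\le CW\sqrt\epsilon$. We obtain
$$\frac{H_k-E}{H_k-\omega}J\phi=Y+o(\vartheta).\tag{37}$$

Let $P$ be the spectral measure of $t(H_k-E)$ in the state $J\phi$. Then
$$\int\frac{y^2\,dP(y)}{y^2+\lambda^2}=[1+o(1)]\frac t{2\lambda\tau},\qquad \int\frac{y\,dP(y)}{1+y^2}=o(\vartheta).\tag{38}$$
The first relation is the squared norm of Eq. (37). The second follows from its inner product with $J\phi$ at $\lambda=1$, since $\mathbb EY=0$ and $\|\Phi-1\|\le CW$.

Set $d\tilde P=(2\tau/t)\,y^2(1+y^2)^{-1}dP$. By Eq. (38), the integrals of $(1+y^2)/(y^2+\lambda^2)$ against $\tilde P$ converge to those against $dy/[\pi(1+y^2)]$. These test functions span a dense subspace of the even continuous functions on $\mathbb R\cup\{\infty\}$. The limit has no mass at infinity, so convergence holds for all bounded continuous even functions. In particular,
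$$1-\operatorname{Re}\mathcal A=\int(1-\cos y)\,dP=[1+o(1)]\frac t{2\tau}\int\frac{1-\cos y}{\pi y^2}\,dy=[1+o(1)]\frac t{2\tau}.$$
Finally, $|\sin y-y/(1+y^2)|\le Cy^2/(1+y^2)$, so Eq. (38) gives $\operatorname{Im}\mathcal A=o(\vartheta)$. Equation (35) follows. ∎

*Conclusion.* We have proved that, at fixed weak disorder, the lattice Dirac and Weyl semimetals of Ref. [6] carry a ballistic mode over exponentially long distances. A packet launched at a node places a fraction $Z$ of its probability in this mode, which moves at the slope of the cone in the spectral function. The mode initially loses probability at the rate (35), and the ballistic description holds up to the corresponding mean free time divided by a logarithm.

Three questions remain open. First, we have not followed the decay to times $t\gtrsim\tau$. Second, we have not proved that the scale $\exp(c_0/W^3)$ is optimal. Heuristically it should be, since a potential bounded by $W$ needs a region of radius about $1/W$ to bind a nodal state. Third, the behavior of the speed near the semimetal–metal crossover lies outside the range of our estimates.
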